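# Geometric thickness of biplanar graphs and of bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that unions of two planar graphs, even of two graphs of treewidth two, have unbounded geometric thickness. This answers a question of Eppstein from 2002. We also prove that, for every fixed $\Delta\ge5$, the largest geometric thickness of an $n$-vertex graph of maximum degree $\Delta$ is $n^{(\Delta-4)/(2\Delta-4)+o(1)}$, and that almost all $\Delta$-regular graphs attain this exponent. This settles the degrees $5,\dots,8$ left open by Barát, Matoušek and Wood.

## 1. Introduction

A *$k$-layer drawing* of a graph is a straight-line drawing together with a partition of the edges into $k$ layers, such that no two edges of a layer cross. By perturbation, we may assume that no three vertices are collinear. These are the $k$-plane graphs of García et al. [10], who study the *biplane* case $k=2$.

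The *geometric thickness* $\bar\theta(G)$ is the least $k$ for which $G$ has a $k$-layer drawing. The *thickness* $\theta(G)$ is the least number of planar graphs whose union is $G$. We answer two basic questions about which graphs can be drawn in a bounded number of layers.

**Thickness.** By Fáry's theorem, $\theta=1$ implies $\bar\theta=1$. Eppstein [9] proved that $\bar\theta$ is unbounded on graphs of thickness three, and asked whether it can be unbounded on graphs of thickness two. Dujmović and Wood [6] repeat the question. The best previous lower bound known to us is $3$, given for example by $K_{6,8}$ [5]. On the positive side, 2-degenerate graphs have $\bar\theta\le4$ [13], and unions of two forests have $\bar\theta=O(\log n)$ [7].

**Theorem 1.** For every $k$ there is a finite graph $G$ that is the union of two graphs of treewidth at most two and has $\bar\theta(G)>k$. In particular, graphs of thickness two have unbounded geometric thickness.

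**Maximum degree.** Duncan, Eppstein and Kobourov [8] proved that maximum degree at most four implies $\bar\theta\le2$. Barát, Matoušek and Wood [3] proved that, for $\Delta\ge9$, some $\Delta$-regular graphs have $\bar\theta\ge n^{1/2-4/\Delta-o(1)}$. They left boundedness open for $5\le\Delta\le8$. The best general upper bound was Malitz's $O(\sqrt{\Delta n})$ [15].

**Theorem 2.** Fix $\Delta\ge5$ and let $\alpha=\dfrac{\Delta-4}{2\Delta-4}$.

- **(a)** As $n\to\infty$ with $\Delta n$ even, almost all labelled $\Delta$-regular graphs on $n$ vertices satisfy $\bar\theta\ge n^{\alpha}/\log^2 n$.
- **(b)** Every $n$-vertex graph of maximum degree at most $\Delta$ satisfies $\bar\theta\le n^{\alpha+o(1)}$.

Thus thickness $t$ bounds geometric thickness exactly when $t\le1$, and maximum degree $\Delta$ bounds it exactly when $\Delta\le4$. For $\Delta=5$ the exponent is $1/6$. For $\Delta=9$ it is $5/14$, where the previous bounds were $1/18$ and $1/2$.

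**Sources of ideas.** Using Ramsey theory to find a grid of edges that traps vertices goes back to [9] and is developed in [13]. Our Lemma 3 is a variant of Eppstein's obstruction. Theorem 2(a) refines the counting argument of [3] by random sampling in the spirit of [4]. In Theorem 2(b), covering a graph evenly by sparse subgraphs, one for each coordinate, is inspired by [1] and by the analogous theorem for twin-width [12].

Sections 2, 3 and 4 are independent of each other.

## 2. Proof of Theorem 1

The graph has red and blue edges. We first show that, in a homogeneous drawing, the edges confine the vertices to prescribed cells of one grid. We then follow a red path that zigzags between ever higher and ever lower rows, and show that it needs many layers.

### 2.1 The graph

Let $I,J$ be linearly ordered sets, whose elements we call *$x$-indices* and *$y$-indices*. The graph $G_T(I,J)$ has vertices $a_i$ for $i\in I$, vertices $c_j$ for $j\in J$, and vertices
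$$v(i_1,\dots,i_t;\,j_1,\dots,j_t)\qquad(1\le t\le T),$$
where $i_1,\dots,i_t\in I$ are distinct and $j_1,\dots,j_t\in J$ are distinct. Write $u_{ij}=v(i;j)$. When the two sequences are understood, $v_t$ is the vertex given by their first $t$ entries, and $v_0=a_{i_1}$. The edges are:

- **red:** $v_tv_{t-1}$ for $t\ge1$, and $v_tv_{t-2}$ for $t\ge2$;
- **blue:** $v_tc_{j_t}$ for $t\ge1$, and $v_tu_{i_tj_t}$ for $t\ge2$.

Each colour class arises from a star forest by repeatedly adding a vertex adjacent to both ends of an existing edge. So each has treewidth at most two.

Fix $k$ and put $T=3k+2$. Suppose for a contradiction that $\bar\theta(G_T(I,J))\le k$ for all finite $I,J$.

### 2.2 Homogeneous drawings

Pairs of order automorphisms of $\mathbb Q$ act on $G_T(\mathbb Q,\mathbb Q)$. The images of an edge or of a tuple of vertices are its *copies*.

There is a real closed field $K$ and a $k$-layer drawing of $G_T(\mathbb Q,\mathbb Q)$, in general position in $K^2$, with the following property:

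> Copies of an edge lie in the same layer. Every integer polynomial in the coordinates of a tuple of vertices has the same sign on all copies of that tuple.

Indeed, the layers and any finite list of such polynomials define finite colourings of pairs of index sets of bounded size. By the product Ramsey theorem [11], a drawing of a sufficiently large finite $G_T(I,J)$ contains a $G_T(I_0,J_0)$ of any prescribed size on which these colourings are constant. Hence every finite set of requirements can be met over $\mathbb R$, and the compactness theorem gives $K$.

By Tarski's quantifier elimination [16], every first-order geometric statement about a tuple also holds for its copies. We call this *homogeneity*.

We often fix some indices and let others, called *parameters*, vary. Parameters range over open intervals that, within each of the two index sets, are pairwise disjoint and contain no fixed index. Automorphisms act independently on these intervals.

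We use three planar facts. They concern finitely many segments, so they transfer from $\mathbb R^2$ to $K^2$.

- **(F1)** Two disjoint connected polygonal sets in a convex polygon or closed half-plane cannot contain four boundary points that alternate between them.
- **(F2)** In a general-position drawing of $K_{3,3}$, the total number of crossings between vertex-disjoint edges is odd (van Kampen; see [14]).
- **(F3)** Let $p,p',q',q$ lie in this order on a line, with $w,w'$ on the same side of it. If $p'w'$ misses $pw$ and $q'w'$ misses $qw$, then $w'$ lies in the triangle $pqw$.

To see (F3), note that otherwise $p'w'$ leaves the triangle through $qw$, and $q'w'$ leaves it through $pw$. By (F1) they would then meet in the triangle, although their only common point is $w'$.

**Lemma 1 (stars).** Let $\gamma$ be a line through two fixed vertices, and let $p\ne p'$ be fixed vertices on the same side of $\gamma$. Let $pw(\sigma)$ and $p'w'(\sigma)$ be edges of one layer that cross $\gamma$, where $\sigma$ is a tuple of parameters. Then, along $\gamma$, all crossings of one star precede all crossings of the other.

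*Proof.* By (F1), the two sets of crossings do not alternate. Hence one of them, $S'$, has no point of the other, $S$, between two of its points. Each point of $S$ therefore precedes all of $S'$ or follows all of $S'$. By homogeneity, the same alternative holds for every $\sigma$. ∎

### 2.3 Grids

A *grid* over open intervals $A,B$ consists of pairwise disjoint segments $\rho_x$ ($x\in A$) and pairwise disjoint segments $\beta_y$ ($y\in B$) such that:

- each $\rho_x$ crosses each $\beta_y$;
- along each segment, the crossings occur in monotone order of their indices;
- the quadrilateral bounded by any $\rho_x,\rho_{x'},\beta_y,\beta_{y'}$, called a *box*, is convex.

The union $\Omega$ of all boxes is convex. A point $z\in\Omega$ determines a Dedekind cut among the $\rho_x$ and another among the $\beta_y$. These are real numbers $X(z)$ and $Y(z)$, the *coordinates* of $z$. The line of $\rho_x$ separates $\{X<x\}$ from $\{X>x\}$, and likewise for $\beta_y$. Consequently **$X$ and $Y$ are weakly monotone along every segment in $\Omega$.**

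**Lemma 2.** Let $i,j,h$ be parameters with ranges $A,B,C$. Let $a(i)$, $c(j)$, $w(i,j,h)$ be vertices that depend on exactly the indicated parameters, except that $w$ need not depend on $h$. Suppose that
$$r(i,j,h)=a(i)\,w(i,j,h)\quad\text{and}\quad b(i,j,h)=c(j)\,w(i,j,h)$$
are edges. After shrinking $A,B,C$, there is a grid of edges over $A,B$ in which every $w(i,j,h)$ lies in $\Omega$ and has coordinates $(i,j)$.

*Proof.* Choose increasing triples $(i_m)$, $(j_m)$, $(h_m)$. The nine paths $a(i_m)\,w(i_m,j_l,h_m)\,c(j_l)$ form a drawing of $K_{3,3}$. Two $r$-edges do not cross, nor do two $b$-edges.

For $m\ne m'$ and $l\ne l'$, whether $r(i_m,j_l,h_m)$ crosses $b(i_{m'},j_{l'},h_{m'})$ depends only on the signs of $m-m'$ and $l-l'$. Each of the four sign patterns occurs nine times. By (F2), an odd number of the patterns give crossings. So for some sign of $m-m'$, exactly one sign of $l-l'$ gives a crossing. Reversing orders if necessary, we obtain, for all $i<i'$, $h<h'$ and $j\ne j'$,
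$$r(i,j,h)\text{ crosses }b(i',j',h')\iff j'<j.\tag{1}$$

Fix $i^*\in A$, $j^*\in B$ and $h_0<h^*$ in $C$. For $x<i^*$ and $y<j^*$ put
$$\rho_x=r(x,j^*,h_0),\qquad \beta_y=b(i^*,y,h^*).$$
By (1), each $\rho_x$ crosses each $\beta_y$. By homogeneity, the crossings occur in monotone order and all have the same orientation. The boundary of a box thus turns the same way at all four corners, so the box is convex. This gives a grid.

Let $x<i<x'<i^*$, $y<j<y'<j^*$ and $h<h_0$. Apply Lemma 1 on the line of $\beta_y$, letting the second parameter range above $y$ and the third below $h^*$. It shows that $r(i,j,h)$ crosses $\beta_y$ between $\rho_x$ and $\rho_{x'}$, just as $\rho_i$ does. This edge misses $\rho_x$, $\rho_{x'}$ and, by (1), $\beta_{y'}$. So exactly one of its ends lies in the box.

Shrinking the box shows that this end has coordinates $(i,j)$. It cannot be $a(i)$, since homogeneity would then give $Y(a(i))=j$ for every $j$. Hence it is $w(i,j,h)$. ∎

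**Lemma 3 (no third direction).** In the setting of Lemma 2, let $f(i,j,h)$ be a third edge at $w(i,j,h)$, crossing a line $\gamma$ through two fixed vertices. Then the crossings are not sorted by $h$. That is, it is impossible that the crossing of $f(i,j,h)$ precedes that of $f(i',j',h')$ whenever $h<h'$.

*Proof.* Take the grid of Lemma 2, and direct $f$ away from $w$. Reversing $A$ or $B$ if necessary, both $X$ and $Y$ weakly increase along $f\cap\Omega$. By homogeneity this holds for all parameter values.

Choose $i<i'$, $j>j'$ and $h_1<h_2<h_3$. Let $Z$ consist of the convex hull of the three points $w(i,j,h_m)$, together with the parts of the edges $f(i,j,h_m)$ from these points to $\gamma$. Define $Z'$ likewise from $(i',j')$. By homogeneity, both sets lie on the same side of $\gamma$.

The two hulls have constant coordinates $(i,j)$ and $(i',j')$. Inside $\Omega$, the segments of $Z'$ have $X\ge i'>i$, and those of $Z$ have $Y\ge j>j'$. So the segments of each set miss the hull of the other. All six segments belong to one layer. Hence $Z$ and $Z'$ are disjoint connected sets.

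If the crossings were sorted by $h$, the six points on $\gamma$ would form three consecutive pairs, each with one point of $Z$ and one of $Z'$. Four of them would alternate, contrary to (F1). ∎

### 2.4 Every vertex lies in its cell

Apply Lemma 2 to $a_i$, $c_j$ and $u_{ij}$, with a dummy parameter $h$. From now on, $\rho,\beta,\Omega,X,Y$ refer to this grid. We use only indices from its two intervals, and identify each interval with $\mathbb Q$. Homogeneity then also applies to statements involving the $\rho_x$ and $\beta_y$.

**Lemma 4.** Every vertex $v_t$ with $t\ge1$ lies in $\Omega$ and has coordinates $(i_1,j_t)$.

*Proof.* **Step 1: on the part of any edge inside $\Omega$, at least one of $X,Y$ is constant.**

Otherwise the edge crosses some $\beta_y$ and some $\rho_x$ inside $\Omega$, where $x$ and $y$ are not among its indices. Let the crossing points have coordinates $(\xi,y)$ and $(x,\eta)$. The real number $\xi$ is fixed by every automorphism of the $x$-indices that fixes those of the edge. Hence $\xi$ is an $x$-index of the edge. Similarly, $\eta$ is one of its $y$-indices.

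Take the copy obtained by moving $\xi$ slightly away from $x$, and $\eta$ slightly towards $y$. In a box with sides on $\beta_y$ and $\rho_x$, the edge and its copy contain chords with alternating ends. They cross by (F1), a contradiction.

**Step 2: the directions of two edges at $v_t$.**

We use induction on $t$; the case $t=1$ is the choice of the grid. For $t\ge2$ put $w=v_t$, $p=v_{t-1}$ and $u=u_{i_tj_t}$. Then $p$ has coordinates $(i_1,j_{t-1})$ and $u$ has coordinates $(i_t,j_t)$. We claim that
$$X=i_1\text{ on }pw\cap\Omega,\qquad Y=j_t\text{ on }uw\cap\Omega.\tag{2}$$

Suppose the first assertion fails. By Step 1, $pw$ crosses some $\rho_x$, with $x$ not an index of $w$, at a point where $Y=j_{t-1}$. Vary $i=i_1$, $j=j_t$ and $h=j_{t-1}$ in small intervals. Of these parameters, the neighbour $v_{t-2}$ of $w$ depends only on $i$, and the neighbour $c_{j_t}$ only on $j$. The crossings of the edges $pw$ with $\rho_x$ are sorted by $h$. This contradicts Lemma 3.

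The second assertion follows in the same way, using $h=i_t$ and some $\beta_y$.

**Step 3: $w\in\Omega$.** By (2), this completes the induction.

Suppose $w\notin\Omega$. Then $pw$ and $uw$ leave every box. By (2), $Y$ is unbounded along $pw\cap\Omega$ and $X$ is unbounded along $uw\cap\Omega$. Reversing orders if necessary, both tend to $+\infty$.

Take a copy $p',u',w'$ whose $x$-indices are smaller, and whose $y$-indices are larger, than all those of $w$. In a suitable box, $pw$ joins the bottom to the top and $u'w'$ joins the left side to the right side. So these two edges cross.

This is the only intersection between the boundaries of the triangles $\Theta=pwu$ and $\Theta'=p'w'u'$. Indeed, corresponding edges lie in the same layer. Each of the bases $pu$ and $p'u'$ lies in $\Omega$, and its coordinates keep it away from the boundary of the other triangle.

The triples $(p,w,u)$ and $(p',w',u')$ have the same orientation. So $\Theta$ is to the left of $\overrightarrow{pw}$ exactly when $\Theta'$ is to the right of $\overrightarrow{u'w'}$. Also, $\overrightarrow{u'w'}$ crosses $\overrightarrow{pw}$ from right to left exactly when $\overrightarrow{pw}$ crosses $\overrightarrow{u'w'}$ from left to right. Therefore either each of these directed edges enters the other triangle, or each leaves it.

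If each leaves, then $p',u'$ are interior to $\Theta$ and $p,u$ are interior to $\Theta'$. The convex hull of $\Theta\cup\Theta'$ then has at most two vertices, which is absurd.

If each enters, then $w'$ is interior to $\Theta$ and $w$ is interior to $\Theta'$. The vertices of the convex hull are then among $p,u,p',u'$. So $w\in\Omega$ by convexity, a contradiction. ∎

### 2.5 A zigzag needs many layers

Call $Y(z)$ the *level* of $z$. A segment $e\subset\Omega$ *spans* the levels strictly between those of its ends. Direct $e$ from its lower end to its higher end; *left* and *right* refer to the sides of its line.

By monotonicity, a point of $\Omega$ on the line of $e$, at a level spanned by $e$, lies on $e$. Hence two disjoint segments have the same left-to-right order at all levels that both span. An end of one segment whose level is spanned by the other lies on the corresponding side.

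Fix $i_1,\dots,i_T$ for the rest of the proof. Call $\mathbf j=(j_1,\dots,j_T)$ *admissible* if
$$\cdots<j_5<j_3<j_1<0<j_2<j_4<\cdots.$$
Put $e_t(\mathbf j)=v_tv_{t+1}$ and $g_t(\mathbf j)=v_tv_{t+2}$. By homogeneity, the layer of $e_t(\mathbf j)$ depends only on $t$.

A number is *beyond* $j_t$ if it has the same sign and larger absolute value. Admissible sequences $\mathbf j,\mathbf j'$ are *compatible* if, for every $l$, both $j_{l+2}$ and $j'_{l+2}$ are beyond both $j_l$ and $j'_l$. In that case their edges $e_t$ span common levels, and so do their edges $g_t$.

In Lemmas 5–7, fix $2\le s\le T-3$ and the entries $j_1,\dots,j_{s-1}$.

**Lemma 5.** There is an order $\prec$, either the usual order or its reverse, with the following property. If $\mathbf j,\mathbf j'$ are compatible and $j_s\prec j'_s$, then $e_t(\mathbf j)$ is left of $e_t(\mathbf j')$, and $g_t(\mathbf j)$ is left of $g_t(\mathbf j')$, whenever $t\ge s$ and these edges exist.

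*Proof.* The edges being compared are vertex-disjoint copies, so they are disjoint. By Lemma 1 on $\beta_0$, with parameter $j_{s+1}$, the order of the two edges $e_s$ depends only on $j_s,j'_s$. By homogeneity, it depends only on whether $j_s<j'_s$. This defines $\prec$.

Assume the assertion for $e_t$, where $t\le T-2$. We prove it for $g_t$ and $e_{t+1}$. Fix the first $t$ entries of both sequences. Compatibility allows $(j_{t+1},j_{t+2})$ and $(j'_{t+1},j'_{t+2})$ to range independently over one product of two intervals, since later entries can be adjusted.

Take $y$ just beyond both $j_t$ and $j'_t$. Lemma 1 on $\beta_y$ gives two facts.

1. The order of the two edges $g_t$ is independent of $j_{t+1},j'_{t+1},j_{t+2},j'_{t+2}$.
2. For fixed $j_{t+1},j'_{t+1}$, the order of the two edges $e_{t+1}$ is independent of $j_{t+2},j'_{t+2}$.

The edges $g_t,e_{t+1}$ form a wedge with apex $v_{t+2}$, oriented the same way in both copies. If the orders in 1 and 2 differed, the two wedges would cut nested intervals from $\beta_y$. Which one is inner would not depend on $j_{t+2},j'_{t+2}$. Choose these entries so that the level of the inner apex is beyond that of the outer apex. This contradicts (F3).

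So the edges $e_{t+1}$ have the same order as the edges $g_t$. In particular, their order is also independent of $j_{t+1},j'_{t+1}$.

If this order differed from that of the edges $e_t$, the wedges $e_t,e_{t+1}$ with apex $v_{t+1}$ would cut nested intervals from $\beta_0$. Choosing $j_{t+1},j'_{t+1}$ to put the inner apex beyond the outer one again contradicts (F3). ∎

Below, to move an entry *slightly* means to move it so little that it reaches neither $0$ nor any other index in use. *Outwards* means away from $0$.

**Lemma 6.** Let $s<t\le T-2$. Obtain $\mathbf j'$ from an admissible $\mathbf j$ by moving $j_s$ slightly and moving $j_t$ slightly outwards. Then $v_t(\mathbf j')$ is right of $e_{t+1}(\mathbf j)$ if $j_s\prec j'_s$, and left of it if $j'_s\prec j_s$.

*Proof.* By symmetry, assume $j_s\prec j'_s$, and choose $j_s\prec\tau_1\prec\tau_2\prec j'_s$. Let $y$ be any rational strictly between $j_t$ and $j_{t+2}$. Obtain $\mathbf j^1$ from $\mathbf j$ by replacing $j_s$ by $\tau_1$ and $j_{t+2}$ by $y$. Obtain $\mathbf j^2$ from $\mathbf j$ by replacing $j_s$ by $\tau_2$. Consecutive members of the list $\mathbf j,\mathbf j^1,\mathbf j^2,\mathbf j'$ are compatible.

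By Lemma 5, the vertex $v_{t+2}(\mathbf j^1)$, which has level $y$, is right of $e_{t+1}(\mathbf j)$ and left of $g_t(\mathbf j^2)$. Take one value of $y$ on each side of $j'_t$ and join the two resulting vertices. This segment shows that $e_{t+1}(\mathbf j)$ is left of $g_t(\mathbf j^2)$ throughout a strip around level $j'_t$.

By Lemma 5 again, $v_t(\mathbf j')$ is right of $g_t(\mathbf j^2)$. Hence it is right of $e_{t+1}(\mathbf j)$. ∎

**Lemma 7.** One of $e_{s-1},e_s$ lies in a layer that contains no $e_t$ with $s+2\le t\le T-1$.

*Proof.* Fix an admissible $\mathbf j$. Obtain $\mathbf j^-$ and $\mathbf j^+$ by moving $j_s$ slightly in the two opposite directions, and moving $j_{s+1}$ slightly outwards. Consider the path
$$P:\quad v_{s+1}(\mathbf j^-),\ v_s(\mathbf j^-),\ v_{s-1},\ v_s(\mathbf j^+),\ v_{s+1}(\mathbf j^+).$$
Every $e_t(\mathbf j)$ with $t\ge s+2$ spans all levels of $P$. By Lemma 6 with $t=s+1$, the ends of $P$ lie on opposite sides of $e_{s+2}(\mathbf j)$. So some edge $f$ of $P$ has its ends on opposite sides of $e_{s+2}(\mathbf j)$.

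We claim that, for $s+2\le t\le T-2$, no vertex $z$ of $P$ lies in the triangle $\Theta_t(\mathbf j)=v_tv_{t+1}v_{t+2}$. By symmetry, suppose this triangle lies to the left of its side $e_{t+1}(\mathbf j)$. Obtain $\mathbf j'$ by the following slight moves:

- move $j_s$ so that $j_s\prec j'_s$;
- move $j_t$ outwards;
- move $j_{t+1}$ and $j_{t+2}$ inwards.

By Lemma 5, both ends of $e_{t+1}(\mathbf j')$ are strictly right of $e_{t+1}(\mathbf j)$. By Lemma 6, so is $v_t(\mathbf j')$, which does not depend on the later entries. Hence $\Theta_t(\mathbf j)$ and $\Theta_t(\mathbf j')$ are disjoint. None of the four moved indices is an index of $z$. By homogeneity, $z$ lies in both triangles or in neither, which proves the claim.

A point of $\Omega$ whose level is spanned by $e_t$, and which lies left of one of $e_t,e_{t+1}$ and right of the other, lies in $\Theta_t$. So the claim shows, by induction on $t$, that the ends of $f$ lie on opposite sides of every $e_t(\mathbf j)$ with $t\ge s+2$. Thus $f$ crosses all these edges. Finally, $f$ is a copy of $e_{s-1}$ or $e_s$. ∎

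Apply Lemma 7 with $s=3r-1$ for $r=1,\dots,k$. We obtain $t_r\in\{3r-2,3r-1\}$ such that the layer of $e_{t_r}$ contains no $e_t$ with $t\ge3r+1$. Then $e_{t_1},\dots,e_{t_k},e_{3k+1}$ lie in $k+1$ different layers. This contradiction proves Theorem 1. ∎

## 3. Proof of Theorem 2(a)

The argument in [3] records the whole order type of a drawing, at a cost of about $n^{4n}$. We show that much less geometric information determines the graph.

We use two known bounds.

- A list of $M\ge N\ge2$ real polynomials of degree at most $D$ in $N$ variables has at most $(50DM/N)^N$ sign patterns [17].
- For large $n$ with $\Delta n$ even, there are at least $(n/(3\Delta))^{\Delta n/2}$ labelled $\Delta$-regular graphs on $n$ vertices [3, Lemma 2].

In this section, $C$ denotes constants depending only on $\Delta$.

**Lemma 8.** For large $n$ and $1\le k\le\sqrt n$, the number of $\Delta$-regular graphs on $\{1,\dots,n\}$ with $\bar\theta\le k$ is at most
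$$(Ck\log n)^{\Delta n}(n/k)^{2n}.$$

*Proof.* Take a $k$-layer drawing in general position with distinct $x$-coordinates. Split each layer into at most $2\Delta$ matchings, and cut these into pieces of at most $\lceil n/k\rceil$ edges. This partitions the edges into $3\Delta k$ noncrossing matchings $M_l$, some possibly empty. Their vertex sets satisfy $|V_l|\le4n/k$ and $\sum_l|V_l|=\Delta n$.

Mark each edge independently with probability $1/\log n$. For $v\in V_l$, follow the open vertical ray upwards from $v$. Let $d(l,v)$ be the number of edges of $M_l$ it meets before the first marked one, or in total if it meets no marked one. Then $\mathbb E\,d(l,v)\le\log n$. By Markov's inequality, some marking has at most $3\Delta n/\log n$ marked edges and satisfies $\sum d(l,v)\le3\Delta n\log n$.

Record the following data.

1. **The sets $V_l$.** Each vertex lies in $\Delta$ of them, so there are at most $(3\Delta k)^{\Delta n}$ possibilities.
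2. **The marked edges, with their matchings.** There are at most $(n^3)^{3\Delta n/\log n}\le C^n$ possibilities.
3. **The numbers $d(l,v)$.** These are $\Delta n$ nonnegative integers with sum at most $3\Delta n\log n$, so there are at most $(C\log n)^{\Delta n}$ possibilities.
4. **For each $l$, the left-to-right order of $V_l$, and the position of each vertex of $V_l$ relative to the line of each marked edge of $M_l$.** Given items 1 and 2, these are the signs of a fixed list of at most $2\sum|V_l|^2\le8\Delta n^2/k$ polynomials of degree at most two in $2n$ variables. There are at most $(Cn/k)^{2n}$ possibilities.

The product of these bounds has the stated form. It remains to recover each $M_l$ from the data.

Sweep $V_l$ from left to right. Maintain the vertically ordered list of the edges of $M_l$ that meet the sweep line, naming each by its left end. On reaching $v$, items 2 and 4 identify the lowest marked edge of the list strictly above $v$, or show that there is none. The number $d(l,v)$ then locates $v$ in the list.

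Record one further bit for each pair $(l,v)$, saying whether $v$ is a left or a right end. This costs a factor $2^{\Delta n}$, which is absorbed in $C$. If $v$ is a left end, insert its edge at the located position. Otherwise that position identifies the edge ending at $v$, which we output and delete. This recovers $M_l$. ∎

Take $k=\lfloor n^\alpha/\log^2n\rfloor$. Since $\alpha(\Delta-2)=\Delta/2-2$, the bound of Lemma 8 is at most
$$\bigl(Cn^2k^{\Delta-2}\log^\Delta n\bigr)^n\le\bigl(Cn^{\Delta/2}(\log n)^{4-\Delta}\bigr)^n.$$
For $\Delta\ge5$ this is $o\bigl((n/(3\Delta))^{\Delta n/2}\bigr)$, proving Theorem 2(a). ∎

## 4. Proof of Theorem 2(b)

We place the vertices in boundedly many tiny clusters. Edges between two clusters do not cross if the displacements of their ends are distinct and satisfy a common increasing linear relation. With $2n$ coordinates, we can impose such relations on almost $2n$ edges. We do this separately in each "digit" of the coordinates, using different edges for different digits.

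Fix $\varepsilon>0$ with $1/\varepsilon$ an integer at least $2$, and put $\gamma=\Delta/2+\varepsilon$. Constants in this section depend only on $\Delta$ and $\varepsilon$, and $n$ is large. Write $e(U)$ for the number of edges inside a vertex set $U$.

### 4.1 Contracting small dense sets

Choose a partition of the vertices that maximises $\sum_P\bigl(e(P)-\gamma(|P|-1)\bigr)$. Each term is nonnegative, since otherwise its part could be split into singletons. As $e(P)\le\Delta|P|/2$, every part has at most $\gamma/\varepsilon$ vertices.

Merging parts does not increase the sum. So the simple graph obtained by contracting the parts satisfies
$$e(U)\le\gamma(|U|-1)\quad\text{for every nonempty }U,\tag{3}$$
and its maximum degree is at most a constant $d$.

Given a $k$-layer drawing of the contracted graph, split its layers into matchings and replace each vertex by a tiny disc containing its part. Each matching yields at most $(\gamma/\varepsilon)^2$ layers of the original graph. The edges inside the discs need at most $(\gamma/\varepsilon)^2$ more. So the original graph has geometric thickness $O(k)$.

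We may therefore assume that $G=(V,E)$ has at most $n$ vertices, has maximum degree at most $d$, and satisfies (3).

### 4.2 An even cover by sparse subgraphs

We use two theorems on matroids [18, Chapter 42].

Let $r$ be the rank function of the graphic matroid of $G$. By (3), $|F|\le\gamma r(F)$ for every $F\subseteq E$. By the matroid union theorem, the unions of two forests are the independent sets of a matroid with rank function
$$r_2(F)=\min_{F'\subseteq F}\bigl(|F\setminus F'|+2r(F')\bigr)\ge 2|F|/\gamma.$$

Write $2/\gamma=A_0/D_0$ in lowest terms, and replace each element of this matroid by $A_0$ parallel elements. Every set now has size at most $D_0$ times its rank. By Edmonds' covering theorem, the ground set can be partitioned into $D_0$ independent sets. So there are $D_0$ unions of two forests covering each edge exactly $A_0$ times.

Split each union into two edge-disjoint rooted forests. For each residue modulo $1/\varepsilon$, form a subgraph by deleting the edges whose depth has that residue. We obtain subgraphs $H_1,\dots,H_D$ covering each edge exactly $A$ times, where $A$ and $D$ are constants with
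$$A/D=2(1-\varepsilon)/\gamma.$$
Each $H_t$ is the union of two forests whose components have at most $S$ vertices, for a constant integer $S$. Hence, for nonempty $U$,
$$e_{H_t}(U)\le2|U|-2\max(1,|U|/S).\tag{4}$$

### 4.3 Independent equations with bounded coefficients

Choose $\kappa:V\to\{1,\dots,d^2+1\}$ taking different values on any two vertices at distance at most two. For $e=uv$ put
$$\ell_e(x,y)=y-(\kappa(u)+\kappa(v))x.$$
Let $q$ be a large prime. The forms $\ell_e$ of the edges at any one vertex are pairwise linearly independent over $\mathbb F_q$.

Give each vertex a variable $p_v\in\mathbb F_q^2$, and each incidence $(e,v)$ a multiplier $\lambda_{e,v}\in\{1,\dots,L\}$. The *half-row* of $(e,v)$ is the linear form $\lambda_{e,v}\ell_e(p_v)$. The *full row* of an edge is the difference of its two half-rows.

A *system* on a connected vertex set $U$ is a set $R$ of half-rows and full rows that involves exactly the vertices of $U$ and uses each incidence at most once. It is *sparse* if
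$$|R|\le2|U|+1-|U|/S.$$

**Lemma 9.** There is a constant $L$ such that, for every sufficiently large prime $q$, the multipliers can be chosen so that no sparse system has a linear dependence with all coefficients nonzero.

*Proof.* Choose the multipliers independently and uniformly, and fix a sparse system $(U,R)$. A dependence is a vector $\mu\in\mathbb F_q^R$ that satisfies, at every $v\in U$, an equation
$$\sum_e\pm\mu_{e,v}\lambda_{e,v}\ell_e=0.\tag{5}$$
Here the sum runs over the used incidences at $v$, and $\mu_{e,v}$ is the coefficient of the row using $(e,v)$.

Reveal the multipliers one vertex at a time. On reaching $v$, take the solution space of the earlier equations, and let $W_v$ be its projection onto the coordinates $\mu_{e,v}$. Call $v$ *unlucky* if the left side of (5), as a linear map $W_v\to\mathbb F_q^2$, has rank less than $\min(2,\dim W_v)$.

Conditionally on the past, $v$ is unlucky with probability at most $2/L$. If $\dim W_v=1$, a nonzero linear polynomial in the multipliers at $v$ would have to vanish. If $\dim W_v\ge2$, take independent $\mu,\mu'\in W_v$. The determinant of their images is
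$$\sum_{e<f}\pm\lambda_{e,v}\lambda_{f,v}\,(\mu_{e,v}\mu'_{f,v}-\mu_{f,v}\mu'_{e,v})\det(\ell_e,\ell_f),$$
a nonzero quadratic polynomial. In both cases the Schwartz–Zippel bound applies.

Suppose a dependence with all coefficients nonzero exists. Then the map at every $v$ has a nonzero kernel. So at each vertex that is not unlucky the map has rank two, and the dimension of the solution space drops by two. There are at most $(|R|-1)/2$ such vertices. Hence at least $|U|/(2S)$ vertices are unlucky.

There are at most $3^{d|U|}$ systems on $U$. The event $B_U$ that some sparse system on $U$ has such a dependence therefore satisfies
$$\Pr(B_U)\le\bigl(2\cdot3^d\,(2/L)^{1/(2S)}\bigr)^{|U|}.$$
This event depends only on the multipliers at $U$.

Each vertex lies in at most $(3d)^m$ connected sets of size $m$. With $z=1/(30d)$, we get $\sum_{U\ni v}z^{|U|}\le1/9$ for every $v$. For a large enough constant $L$,
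$$\Pr(B_U)\le(8z/9)^{|U|}\le z^{|U|}\prod_{U':\,U'\cap U\ne\emptyset}\bigl(1-z^{|U'|}\bigr).$$
This is the hypothesis of the general Lovász Local Lemma [2]. So some choice of multipliers avoids every $B_U$. ∎

Fix such multipliers. Call a set of edges *spread* if its members are pairwise at distance more than $4S$.

**Lemma 10.** If $F$ is spread, then for each $t$ the full rows of $H_t\setminus F$, together with the $2|F|$ half-rows of $F$, are linearly independent.

*Proof.* Otherwise take a minimal dependent subset $R$, and let $U$ be the set of vertices it involves. By minimality, $U$ is connected and the dependence has all coefficients nonzero.

If $U$ meets at most one edge of $F$, then $R$ has at most two half-rows, and (4) shows that $R$ is sparse.

If $U$ meets $g\ge2$ edges of $F$, choose a vertex of $U$ on each. The balls of radius $2S$ around these vertices in $G[U]$ are disjoint, and each has at least $2S$ vertices. So $R$ has at most $2g\le|U|/S$ half-rows, and (4) again shows that it is sparse.

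Both cases contradict Lemma 9. ∎

### 4.4 Random solutions

By Bertrand's postulate, choose the prime $q$ so that
$$n^{1+\varepsilon}\le q^{2D-A}=O(n^{1+\varepsilon}).$$
Independently for each $t$, choose $p^t=(p^t_v)_{v\in V}$ uniformly among the vectors on which all full rows of $H_t$ vanish.

Write each edge as $e=uv$ with $\kappa(u)<\kappa(v)$. Its *profile* consists of the set $\{t:e\in H_t\}$ and the $D$ pairs $(\ell_e(p_u^t),\ell_e(p_v^t))\in\mathbb F_q^2$.

Let $F$ be spread. By Lemma 10, its half-rows are jointly uniform on the solution space of $H_t\setminus F$. Now condition on the equations of $F\cap H_t$. The pairs belonging to different edges of $F$ remain independent. Each is uniform on $q$ values if $e\in H_t$, and on $q^2$ values otherwise. So the profiles of the edges of $F$ are independent, each uniform on $q^{2D-A}$ values.

Put $f=2+1/\varepsilon$. The expected number of spread sets of $f$ edges with a common profile is
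$$O\bigl(n^f\,n^{-(1+\varepsilon)(f-1)}\bigr)=O(n^{-\varepsilon}).$$
Fix a choice with no such set. Since degrees are bounded, every sufficiently large set of edges contains $f$ spread edges. Hence **each profile is shared by $O(1)$ edges.**

### 4.5 The drawing

Represent each $p_v^t$ by a vector in $\{0,\dots,q-1\}^2$. Fix a transcendental real number $\omega$, and put $P_v=\sum_t\omega^tp_v^t\in\mathbb R^2$. The *defect* of $e=uv$ is
$$\delta(e)=\lambda_{e,u}\ell_e(P_u)-\lambda_{e,v}\ell_e(P_v)=\sum_t\omega^t\delta_t(e).$$
Each $\delta_t(e)$ is an integer of absolute value $O(q)$. If $e\in H_t$, it is divisible by $q$ and so has only $O(1)$ possible values.

Group the edges according to
$$\kappa(u),\quad\kappa(v),\quad\lambda_{e,u},\quad\lambda_{e,v},\quad\{t:e\in H_t\},\quad\delta(e).$$
There are $O(q^{D-A})$ groups. Split each group into $O(1)$ layers in which all profiles are distinct.

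Within a layer, all edges have the same colours $a<b$ and the same form $\ell$. The pairs $(\ell(P_u),\ell(P_v))$ are distinct, because the profiles are distinct and $\omega$ is transcendental. They lie on one line of positive slope, because the multipliers and the defect are fixed. So any two of them are strictly ordered in the same way in both coordinates.

Place each vertex $v$ at
$$(\kappa(v),\kappa(v)^2)+\eta P_v,$$
where $\eta>0$ is small. For the layer above, $\ell(a,a^2)=\ell(b,b^2)=-ab$. Apply the invertible affine map
$$(x,y)\mapsto\bigl(x,(\ell(x,y)+ab)/\eta\bigr).$$
As $\eta\to0$, the image of $uv$ tends to the segment from $(a,\ell(P_u))$ to $(b,\ell(P_v))$. These limiting segments are pairwise disjoint. So, for small $\eta$, every layer consists of pairwise disjoint segments. A further small perturbation makes the vertices distinct and puts them in general position.

The number of layers is
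$$O(q^{D-A})=O\bigl(n^{(1+\varepsilon)(D-A)/(2D-A)}\bigr).$$
As $\varepsilon\to0$ we have $A/D\to4/\Delta$, so the exponent tends to
$$\frac{1-4/\Delta}{2-4/\Delta}=\frac{\Delta-4}{2\Delta-4}.$$
This proves Theorem 2(b). ∎

## 5. Remaining questions

The proof of Theorem 1 uses Ramsey theory and gives no useful growth rate. How large can the geometric thickness of an $n$-vertex graph of thickness two be? Our construction also uses triangles in both colours, so it does not decide whether unions of two forests have bounded geometric thickness [6].
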